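\documentclass[a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{Prop}[theo]{Proposition}
\newtheorem{Coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{Exam}[theo]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbf L}
\newcommand{\KK}{\mathsf K}
\newcommand{\LC}{\mathcal L}
\newcommand{\NC}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spin}{\mathrm{Spin}}

\title{Witt groups of split flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Witt groups of every split flag variety $G/P$, with any twist, form a free module over the Witt ring of the base. The degrees of a basis are given by the Betti numbers of the real flag manifold, and the Grothendieck--Witt spectrum splits accordingly. The base is any quasi-compact quasi-separated scheme: it may be singular, and $2$ need not be invertible. The proof compares two Koszul complexes, one coming from a maximal compact subgroup and one from representation rings modulo $2$.
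\end{abstract}
\maketitle

\section{Introduction}

The Chow groups and the K-theory of a split flag variety are free on the Schubert cells. For Witt groups the connecting homomorphisms between cells need not vanish, and it is not clear that the outcome is free at all. Over a general base this has been established one family at a time: for projective spaces and split quadrics \cite{Wa,Ne}, for Grassmannians by Balmer--Calm\`es \cite{BC}, and for spinor varieties by Hudson--Martirosian--Xie \cite{HMX}, whose base is regular and contains $\frac12$. More recently, Huang--Xie computed the Hermitian K-theory of Grassmannians \cite{HX1} (see also \cite{Ro,SX}) and of Lagrangian Grassmannians \cite{HX2}. Projective bundles are treated without inverting $2$ in \cite{CHN}.

More is known over algebraically closed fields, where the Witt ring of the base is $\F_2$ and the problem is to find the ranks. Zibrowius settled full flag varieties \cite{Z2} and the vanishing of twisted groups \cite{Z3}, and Hemmert treated the classical types \cite{He}. Hemmert--Zibrowius \cite{HZ} handled many exceptional varieties, but left cases of types $E_6$, $E_7$ and $E_8$ open. Over other fields, Hudson--Matszangosz--Wendt computed the Witt-sheaf cohomology in type $A$. They conjectured that the Witt groups and the Hermitian K-theory decompose accordingly \cite[\S1.3]{HMW}.

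We treat all types, all twists and all bases together. Let $G$ be a split semisimple simply connected group over $\Z$, let $P$ be a standard parabolic subgroup, and put $X=G/P$. A line bundle $\LC$ on $X$ defines a sign local system $\Q(\LC)$ on the manifold $X(\R)$. Set
\[
b_j=\dim H^j(X(\R);\Q(\LC)),\qquad
m=\tfrac12\Big(\#\{\text{Schubert cells of }X\}-\sum_j b_j\Big).
\]

\begin{theo}\label{main}
There are classes in $W^*(X,\LC)$, with $b_j$ of them in degree $j$ for each $j$, that have the following property. For every quasi-compact quasi-separated scheme $S$, every line bundle $\NC$ on $S$ and every $i$, multiplication by these classes is an isomorphism
\[
\bigoplus_j W^{i-j}(S,\NC)^{\oplus b_j}\xrightarrow{\ \cong\ } W^i(X\times S,\LC\boxtimes\NC).
\]
Moreover, there is an equivalence of spectra
\[
GW^{[i]}(X\times S,\LC\boxtimes\NC)\simeq
\bigoplus_j GW^{[i-j]}(S,\NC)^{\oplus b_j}\oplus\KK(S)^{\oplus m}.
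\]
\end{theo}

Theorem \ref{numerical} gives the total rank and shows that $H^*(X(\R);\Z(\LC))$ has no odd torsion. Corollary \ref{bundles} treats bundles with a complete flag over a regular base. In type $A$ the Witt-sheaf cohomology groups over a field are free of ranks $b_j$ by \cite{HMW}, so Theorem \ref{main} yields the additive decompositions conjectured there.

\begin{Exam}
For the spinor variety $OG_+(n,2n)$ one has $X(\R)=SO(n)$. For $n=7$ its Poincar\'e polynomial is $(1+t^3)(1+t^7)(1+t^{11})$, whose exponents are the sizes of the eight even shifted Young diagrams of \cite{HMX}. Theorem \ref{main} removes the hypotheses of regularity and of $\frac12$ from \cite[Theorem 1.1]{HMX}, and lifts that result to Grothendieck--Witt spectra.
\end{Exam}

\begin{Exam}\label{e8}
For $X=E_8/P_8$, one of the cases left open over $\C$ in \cite{HZ}, we obtain
\begin{align*}
GW^{[i]}(X\times S)&\simeq GW^{[i]}(S)^{\oplus4}\oplus GW^{[i-3]}(S)^{\oplus4}\oplus\KK(S)^{\oplus116},\\
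GW^{[i]}(X\times S,\mathcal O(1))&\simeq GW^{[i-1]}(S)^{\oplus4}\oplus GW^{[i-2]}(S)^{\oplus4}\oplus\KK(S)^{\oplus116}.
\end{align*}
The Betti numbers are computed at the end of Section \ref{odd}.
\end{Exam}

Unlike \cite{BC,HMX}, we compute no connecting homomorphisms, and we do not describe the basis by Schubert geometry. Instead, the real points give a lower bound for the size of the Witt groups over $\C$, and representation rings give an upper bound. A finite computation, carried out by hand in the appendix, shows that the bounds agree. This excludes $2$-torsion over $\R$ and allows us to lift a basis to $\Z$. A decomposition of the diagonal then carries the result to every base.

The use of Tate cohomology of representation rings is due to Zibrowius \cite{Z2,Z3}, following Bousfield. The use of orbit sums and of involutions in the Weyl group comes from \cite{HZ}, and our computation modulo $2$ in the classical types overlaps with \cite{He}.

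\medskip
\noindent\textbf{Convention.} We write $\LL(Z,\LC)$ for the L-theory spectrum of $\Perf(Z)$ with the symmetric Poincar\'e structure $E\mapsto\hom(E\otimes E,\LC)^{hC_2}$, and $W^i(Z,\LC)=\pi_{-i}\LL(Z,\LC)$. The spectrum $GW^{[i]}$ is formed with $\LC[i]$, and $\KK$ is connective K-theory; see \cite{CDH,CHN}. Both $W^i$ and $GW^{[i]}$ are $4$-periodic in $i$. When $2$ is invertible they are the theories of Balmer and Schlichting for perfect complexes.

\section{Geometry of flag varieties}

\subsection{The universal torsor}
Let $I$ be the set of simple roots of the Levi subgroup $M\subset P$. The derived group $H=H_I$ of $M$ is simply connected. Put $Y=G/H$. The map $G/M\to X$ is a Zariski locally trivial bundle of affine spaces. The map $Y\to G/M$ is a torsor under the split torus $M/H$, whose character group is $\Pic(X)$.

Let $w_I$ be the longest element of the Weyl group of $H$, and let $k$ be the number of orbits of $-w_I$ on $I$. Let $r$ be the corresponding number for $G$. We write $H_*(y;R)$ for the Koszul homology of a sequence $y$ in a ring $R$.

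\subsection{Real points}
Choose maximal compact subgroups $K_I\subset K$ of the connected groups $H(\R)\subset G(\R)$. Since $G\to Y$ is Zariski locally trivial, $Y(\R)=G(\R)/H(\R)\simeq K/K_I$. Up to homotopy, $Y(\R)\to X(\R)$ is a covering with group dual to $\Pic(X)/2$. Hence
\begin{equation}\label{cover}
H^*(K/K_I;\Z[\tfrac12])=\bigoplus_{\LC\in\Pic(X)/2}H^*(X(\R);\Z[\tfrac12](\LC)).
\end{equation}
Let $b(I)$ be the rank of this group. Up to isogenies of $2$-power degree, $K$ is as follows \cite{Kn}:
\[
\begin{array}{c|c|c|c|c}
A_{n-1}&B_n&C_n&D_n&G_2\\\hline
SO(n)&SO(n+1)\times SO(n)&U(n)&SO(n)^2&Sp(1)^2
\end{array}
\]
\[
\begin{array}{c|c|c|c}
F_4&E_6&E_7&E_8\\\hline
Sp(3)\times Sp(1)&Sp(4)&SU(8)&SO(16)
\end{array}
\]
Thus $K$ has rank $r$ and $K_I$ has rank $k$.

Let $F$ be a field of characteristic $\ne2$. Let $\fs$ be the Lie algebra of a maximal torus of $K_I$, and write $F[\fs]$ for the cohomology of the classifying space of this torus. By the table, $H^*(BK_I;F)$ is the polynomial ring of invariants of the Weyl group $\WW(K_I)$. The ring $F[\fs]$ is free over it of rank $|\WW(K_I)|$. The same holds for $K$.

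The $r$ generators of $H^*(BK;F)$ generate an ideal $\fa_F\subset H^*(BK_I;F)$. Let $h_F(I)$ be the total dimension of their Koszul homology on $H^*(BK_I;F)$. The Eilenberg--Moore spectral sequence, which collapses over $\Q$ by Cartan's theorem \cite[Chapters 7--8]{Mc}, gives
\begin{equation}\label{cartan}
\dim H^*(K/K_I;F)\le h_F(I),\qquad b(I)=h_\Q(I).
\end{equation}

\subsection{Representation rings}
Let $C_2$ act on representation rings by duality, and put
\[
\bar A_I=\hat H^0(C_2;R(H)),\qquad \bar B=\hat H^0(C_2;R(G)).
\]
These are polynomial rings over $\F_2$ in $k$ and $r$ variables; see \cite{Z3} or Proposition \ref{reps}. Write $\bar B=\F_2[y_1,\dots,y_r]$ with the $y_i$ of even rank. Put
\[
\fa_2=(y)\bar A_I,\qquad h_2(I)=\dim H_*(y;\bar A_I).
\]
The ideal $\fa_2$ contains the restriction of every self-dual virtual character of $G$ of even rank.

\subsection{Comparison of the two ideals}
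Call a set $J$ of simple roots \emph{special} if $w_J$ acts as $-1$ on its span. Then $\bar A_J=R(H_J)/2$. Every $I$ contains a special $J$ with $|J|=k$: replace the components $A_n$, $D_{2n+1}$ and $E_6$ by $\lceil n/2\rceil A_1$, $D_{2n}$ and $D_4$. The next proposition is proved in the appendix.

\begin{Prop}\label{colength}
Let $G$ be simple and let $I=J$ be special. There is an integer $c=c(J)$ such that:
\begin{enumerate}
\item for every field $F$ of characteristic $\ne2$, the ideal $\fa_F$ has colength $c$ and can be generated by $k+1$ elements;
\item $\fa_2$ contains $k+1$ elements generating an ideal of colength at most $c$.
\end{enumerate}
For nonempty proper $J$ in the exceptional types, the values of $c$ are
\[
\begin{array}{c|l}
G_2&A_1,\tilde A_1:\ 2\\
F_4&A_1,\tilde A_1,B_2,B_3:\ 2,\qquad A_1+\tilde A_1:\ 4,\qquad C_3:\ 3\\
E_6,E_7,E_8&kA_1\ (k\le3):\ 2^kk!,\qquad D_4:\ 24\\
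E_7&(3A_1)'':\ 24,\qquad 4A_1:\ 144,\qquad D_4+A_1:\ 48,\qquad D_6:\ 8\\
E_8&4A_1:\ 384,\qquad D_4+A_1:\ 192,\qquad D_6:\ 48,\qquad E_7:\ 8.
\end{array}
\]
In $E_7$ the third row refers to the class $(3A_1)'$.
\end{Prop}

\begin{lem}\label{koszul}
Let $R$ be a polynomial ring in $k$ variables over a field, and let $y=(y_1,\dots,y_r)$ generate an ideal of finite colength.
\begin{enumerate}
\item If $f_0,\dots,f_k\in(y)$ generate an ideal of finite colength $c$, then $\dim H_*(y;R)\le2^{r-k}c$. Equality holds if and only if $(f)=(y)$.
\item If $(y)$ is locally generated by $k+1$ elements, then the algebra $H_*(y;R)$ is generated by $H_0$ and $H_1$.
\end{enumerate}
\end{lem}

\begin{proof}
By depth sensitivity $H_p(f;R)=0$ for $p>1$. The Euler characteristic is zero because $k+1>\dim R$. So $\dim H_*(f;R)=2c$. Adjoining an element to a sequence at most doubles the dimension of its Koszul homology, with equality exactly when the element acts as zero on that homology. This happens exactly when the element lies in the ideal of the sequence. Therefore
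\[
2^{k+1}\dim H_*(y;R)=\dim H_*(f,y;R)\le 2^r\cdot2c,
\]
with equality as stated.

For (2) we may localize and assume $r>k$. After an invertible linear change, $y_i=0$ for $i>k+1$. The homology is then the tensor product of $H_*(y_1,\dots,y_{k+1};R)$, which lies in degrees $0$ and $1$, with an exterior algebra on classes of degree $1$.
\end{proof}

\section{Witt groups of flag varieties}

\subsection{Some preliminary results}
We recall the foundations that we need.

\begin{theo}[{\cite{CDH}; see also \cite{CHN,WW}}]\label{formal}
L-theory commutes with filtered colimits, vanishes on hyperbolic categories, and sends Poincar\'e--Verdier sequences to fibre sequences. There is a natural fibre sequence $\KK_{hC_2}\to GW\to\LL$. The functors $\KK$ and $\LL$, and the transformation $\LL\to\KK^{tC_2}$, are lax symmetric monoidal.
\end{theo}

We use the last transformation only after truncation, as a map $\LL\to\KK_0^{tC_2}$. Put $\Lambda=\LL(\Z)$. There are maps of commutative ring spectra
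\[
\Lambda\to\LL(\R)\to\LL(\C)\to\Z^{tC_2}.
\]
Their homotopy rings are
\[
\Z[\beta^{\pm1},\epsilon]/(2\epsilon,\epsilon^2),\qquad
\Z[\beta^{\pm1}],\qquad \F_2[\beta^{\pm1}],\qquad \F_2[t^{\pm1}],
\]
with $|\beta|=4$, $|\epsilon|=1$ and $|t|=2$. Moreover $\pi_1\LL(\Z[\frac12])=0$, and $\LL(\F_2)\to\Z^{tC_2}$ is an equivalence; see \cite[III]{CDH}. For a $\Lambda$-module $Q$ we write $Q_\R$ and $Q_\C$ for its base changes to $\LL(\R)$ and $\LL(\C)$. Note that $Q_\C\simeq Q_\R/2$.

\begin{theo}[{Localization, d\'evissage and homotopy invariance \cite{CHN}}]\label{regular}
On regular noetherian schemes of finite dimension, $\LL$ satisfies Zariski descent and is $\mathbb A^1$-invariant. For a closed embedding $Z\subset U$ of such schemes, of codimension $d$ and with normal bundle $N$, pushforward and restriction give a fibre sequence
\[
\Sigma^{-d}\LL(Z,\LC\otimes\det N)\to\LL(U,\LC)\to\LL(U-Z,\LC).
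\]
It is compatible with products.
\end{theo}

\begin{theo}[{Real realization \cite{Ba}}]\label{real}
Real realization is an equivalence $SH(\R)[\frac12,\eta^{-1}]\simeq SH[\frac12]$.
\end{theo}

Witt theory over $\R$ is represented by an $\eta$-periodic spectrum. Applying Theorem \ref{real} to the Thom space of $\LC$ gives an Atiyah--Hirzebruch spectral sequence
\begin{equation}\label{ahss}
H^*(X(\R);\Z[\tfrac12](\LC))[\beta^{\pm1}]\Longrightarrow W^*(X_\R,\LC)[\tfrac12].
\end{equation}
Like every such spectral sequence, it degenerates rationally.

\begin{lem}\label{torsor}
Let $Z$ be regular noetherian of finite dimension, and let $E\to Z$ be a torsor under a split torus $T$. Write $\NC_\mu$ for the line bundle attached to a character $\mu$. Pullback and the tautological trivializations give an equivalence
\[
\bigoplus_{\mu\in X^*(T)/2}\LL(Z,\LC\otimes\NC_\mu)\simeq\LL(E,\LC).
\]
In particular, $\LL(Y)\simeq\bigoplus_{\LC\in\Pic(X)/2}\LL(X,\LC)$.
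\end{lem}

\begin{proof}
By descent and induction we may take $E=Z\times\mathbb G_m$, with coordinate $t$. Theorem \ref{regular} gives a fibre sequence $\LL(Z,\LC)\to\LL(E,\LC)\to\LL(Z,\LC)$. The boundary of $\langle t\rangle$ is, up to sign, the Koszul form of the zero section. So multiplication by $\langle t\rangle$ splits the sequence.
\end{proof}

\begin{lem}\label{free}
Let $Q$ be a perfect $\Lambda$-module. If $\pi_*Q_\R$ is torsion-free and $\pi_*Q\to\pi_*Q_\C$ is surjective, then $Q$ is a finite sum of shifts of $\Lambda$.
\end{lem}

\begin{proof}
We have $\pi_*Q_\C=\pi_*Q_\R/2$. In each degree the cokernel of $\pi_*Q\to\pi_*Q_\R$ is therefore finitely generated and $2$-divisible. It vanishes after inverting $2$, since $\Lambda[\frac12]=\LL(\R)[\frac12]$, so it is zero. Lifting a basis gives a map from a free module to $Q$ whose cofibre $Q'$ satisfies $Q'_\R=0$.

Let $\mathfrak d$ be the fibre of $\Lambda\to\LL(\R)$; its homotopy is the ideal $(\epsilon)$. The fibre of $\Lambda\to\LL(\Z[\frac12])$ is the $\Lambda$-module
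\[
\Sigma^{-1}\LL(\F_2)\simeq\Sigma^{-1}\Z^{tC_2}\simeq\Sigma^{-1}\LL(\C)\oplus\Sigma\LL(\C).
\]
It maps to $\mathfrak d$, and this map hits $\epsilon$. Hence $\mathfrak d\simeq\Sigma\LL(\C)$. Thus $Q'\otimes_\Lambda\mathfrak d=0$ as well, and $Q'=0$.
\end{proof}

\subsection{Change of base}

\begin{Prop}\label{kunneth}
The $\Lambda$-module $\LL(X,\LC)$ is perfect, and
\[
\LL(X,\LC)\otimes_\Lambda\Z^{tC_2}\simeq\KK_0(X)^{tC_2},
\]
where $C_2$ acts by the $\LC$-twisted duality. For all $(S,\NC)$ as in Theorem \ref{main}, external products give equivalences
\[
\LL(X,\LC)\otimes_\Lambda\LL(S,\NC)\simeq\LL(X\times S,\LC\boxtimes\NC),\qquad
\KK(X)\otimes_{\KK(\Z)}\KK(S)\simeq\KK(X\times S).
\]
\end{Prop}

\begin{proof}
Filter $X$ by open subschemes, adding one Schubert cell at a time. By Theorem \ref{regular}, each cell contributes a shift of $\Lambda$ to L-theory. It contributes a short exact sequence with kernel $\Z$ to $\KK_0$. Induction proves the first two assertions, as in \cite{Z1}. It also proves the product formulas when $S$ is smooth over $\Z$, and in particular when $S=X$.

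For general $S$ we use the standard argument with the diagonal. Let $\mathcal D$ be the symmetric monoidal $\infty$-category of idempotent complete $\Z$-linear stable $\infty$-categories with duality. It is the homotopy fixed point category of the involution $\mathcal C\mapsto\mathcal C^{op}$, and $\LL$ is a lax symmetric monoidal functor from $\mathcal D$ to $\Lambda$-modules. Let $x,s\in\mathcal D$ correspond to $(X,\LC)$ and $(S,\NC)$. Then $x\otimes s$ corresponds to $(X\times S,\LC\boxtimes\NC)$ by \cite{BFN}.

Let $x^\vee$ correspond to $(X,\LC^{-1}\otimes\omega_{X/\Z}[d])$, with $d$ the relative dimension. Grothendieck duality makes $R\Gamma(-\otimes-)$ a pairing $x^\vee\otimes x\to1$. It is perfect on underlying categories since $X$ is smooth and proper. Hence it is perfect in $\mathcal D$ \cite[4.6.1.11]{Lu}. By the case $S=X$, the class of the coevaluation lifts to an element
\[
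\delta\in\pi_0(\LL(x)\otimes_\Lambda\LL(x^\vee)).
\]
Let $\mu_s$ be the external product, and let $\nu_s$ be the composite
\[
\LL(x\otimes s)\xrightarrow{\ \delta\ }\LL(x)\otimes_\Lambda\LL(x^\vee\otimes x\otimes s)
\xrightarrow{\ \mathrm{ev}\ }\LL(x)\otimes_\Lambda\LL(s).
\]
The triangle identity gives $\mu_s\nu_s=\mathrm{id}$. Since $\mu_1$ is the identity, so is $\nu_1$. Therefore $\nu_s\mu_s=\nu_1\otimes\mathrm{id}=\mathrm{id}$. The same proof applies to $\KK$.
\end{proof}

\subsection{Witt groups of representations}
Over fields, the next result goes back to Calm\`es--Hornbostel \cite{CH}.

\begin{Prop}\label{reps}
Let $M$ be a split reductive group over $\Z$ with longest Weyl group element $w_0$, and let $\lambda$ be a character of $M$. Put $\mu^*=\lambda-w_0\mu$. Then $\LL(BM,\lambda)$ is free over $\Lambda$ on classes $a_\mu$ of even degree, indexed by the dominant weights with $\mu=\mu^*$. Moreover
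\[
\LL(BM,\lambda)\otimes_\Lambda\Z^{tC_2}\simeq R(M)^{tC_2}
\]
for the $\lambda$-twisted duality. The ring $\pi_*\LL(BG)$ is polynomial over $\pi_*\Lambda$ on $r$ generators of even degree.
\end{Prop}

\begin{proof}
Let $\Pi$ be a finite set of dominant weights, stable under $*$ and closed downwards in the dominance order. Let $\mathcal C_\Pi\subset\Perf(BM)$ consist of the complexes whose cohomology has all its dominant weights in $\Pi$. These categories exhaust $\Perf(BM)$.

For $\mu$ maximal in $\Pi$, the Weyl module $\Delta(\mu)$ satisfies $R\mathrm{Hom}(\Delta(\mu),V)=V_\mu$ on $\mathcal C_\Pi$. This is a standard consequence of Kempf's vanishing theorem \cite[II.4 and II.B]{Ja}. Thus $V\mapsto V_\mu$ has the fully faithful left adjoint $\Delta(\mu)\otimes-$, and removing $\mu$ and $\mu^*$ from $\Pi$ gives a split Poincar\'e--Verdier sequence.

If $\mu\ne\mu^*$, the quotient is hyperbolic. If $\mu=\mu^*$, the quotient is $\Perf(\Z)$, and a form on $V$ induces the form $\langle v,\dot w_0v'\rangle$ on $V_\mu$. Here $\dot w_0$ is the Tits lift of $w_0$, whose square is central. The induced form is $\mu(\dot w_0^2)$-symmetric. So the quotient has L-theory $\Lambda$ or $\Sigma^2\Lambda$, according to this sign. The comparison with Tate cohomology follows by induction and passage to the colimit.

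The category $\Perf(BM)$ splits according to central characters, and the sign is constant on each summand preserved by the duality. Within such a summand all generators therefore have the same degree. Since $\pi_{-1}\Lambda=0$, all connecting maps vanish. We may take for $a_\mu$ any class with weights $\le\mu$ that lifts a generator of the quotient.

For $G$ and $\lambda=0$, the forms on highest weight spaces multiply. So $a_\mu a_\nu$ is a possible choice of $a_{\mu+\nu}$. The monoid of self-dual dominant weights is free on $r$ generators, which proves the last assertion.
\end{proof}

Let $A$ and $B$ be the even parts of $\pi_*\LL(BH)$ and $\pi_*\LL(BG)$, with $\beta$ set equal to $1$. They are polynomial rings over $\Z$, with $A/2=\bar A_I$ and $B/2=\bar B$. Subtracting constants, choose homogeneous generators $y_1,\dots,y_r$ of $B$ that vanish in $\Lambda$.

\subsection{An Eilenberg--Moore formula}
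The identification $Y=BH\times_{BG}\mathrm{Spec}\,\Z$ gives a ring map
\[
N:=\LL(BH)\otimes_{\LL(BG)}\Lambda\longrightarrow\LL(Y).
\]

\begin{Prop}\label{EM}
The map $N_\C\to\LL(Y)_\C$ is an equivalence.
\end{Prop}

\begin{proof}
Choose representatives $\lambda$ for $X^*(M)/2$. A self-dual dominant weight of $H$ has exactly one lift $\mu$ to $M$ for which $\mu+w_I\mu$ is one of these representatives. By Proposition \ref{reps} and its proof, restriction gives $\bigoplus_\lambda\LL(BM,\lambda)\simeq\LL(BH)$. This is compatible with Lemma \ref{torsor}.

We may extend scalars further from $\LL(\C)$ to $\Z^{tC_2}$. By Propositions \ref{kunneth} and \ref{reps}, the summand indexed by $\lambda$ becomes
\[
R(M)^{tC_2}\otimes_{R(G)^{tC_2}}\Z^{tC_2}\longrightarrow\KK_0(X)^{tC_2}.
\]
Now $R(M)$ is free over $R(G)$ \cite{St}, and $\KK_0(X)=R(M)\otimes_{R(G)}\Z$ \cite{Pa}. For an $R(G)$-module $V$ with compatible involution, consider
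\[
R(M)^{tC_2}\otimes_{R(G)^{tC_2}}V^{tC_2}\longrightarrow(R(M)\otimes_{R(G)}V)^{tC_2}.
\]
This is an equivalence for $V=R(G)$, and both sides vanish for $V=R(G)\otimes\Z[C_2]$. Every $C_2$-lattice is a sum of copies of $\Z$, $\Z[C_2]$ and $\Z_-=\Z[C_2]/\Z$. So the map is an equivalence whenever $V$ is the tensor product of $R(G)$ with a lattice. The Koszul complex on the rank-reduced fundamental characters is a finite resolution of $\Z$ by such modules.
\end{proof}

Filtering the three ring spectra by their Whitehead towers gives a multiplicative K\"unneth spectral sequence for $N$. It maps to the one for $N_\C$, which reads
\begin{equation}\label{kss}
E^2_p=H_p(y;\bar A_I)\Longrightarrow W^*(Y_\C).
\end{equation}
Here and below, total Witt groups are graded by $\Z/4$. By \eqref{cover}, \eqref{ahss} and Lemma \ref{torsor}, the finitely generated group $W^*(Y_\R)$ has rank $b(I)$. Since $\LL(Y)_\C\simeq\LL(Y)_\R/2$, we obtain the following.

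\begin{Coro}\label{ineq}
For all $G$ and $I$ we have $b(I)\le\dim W^*(Y_\C)\le h_2(I)$. If $b(I)=h_2(I)$, then $W^*(Y_\R)$ has no $2$-torsion and \eqref{kss} degenerates.
\end{Coro}

\subsection{The main theorem}

\begin{theo}\label{numerical}
Let $G$ be simple, and let $J\subset I$ be special with $|J|=k$. Then \eqref{cover} is a free $\Z[\frac12]$-module, and
\[
b(I)=h_2(I)=2^{r-k}\,c(J)\,\frac{|\WW(K_J)|}{|\WW(K_I)|}.
\]
The algebra $H_*(y;\bar A_I)$ is generated by $H_0$ and $H_1$.
\end{theo}

\begin{proof}
Proposition \ref{colength}, Lemma \ref{koszul} and Corollary \ref{ineq} give
\[
b(J)\le h_2(J)\le2^{r-k}c(J)=h_F(J)
\]
for every $F$. Taking $F=\Q$ and using \eqref{cartan}, we get equality throughout. In particular, $(y)\bar A_J$ is generated by $k+1$ elements.

Put $d'=|\WW(K_I)|/|\WW(K_J)|$. The ring $H^*(BK_J;F)$ is free of rank $d'$ over $H^*(BK_I;F)$. So $h_F(I)=h_F(J)/d'$ is independent of $F$. By \eqref{cartan}, the module \eqref{cover} is free of rank $b(J)/d'$.

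The ring $R(H_J)$ is finite over $R(H_I)$, which is finite over its $C_2$-invariants. Hence $\bar A_I\to\bar A_J$ is a finite map of polynomial rings of the same dimension. It is therefore faithfully flat, of some degree $d$, and $h_2(I)=h_2(J)/d$. Corollary \ref{ineq}, applied to the pair $(H_I,J)$, says that $d'\le d$. Thus $h_2(I)\le b(I)$, and equality holds by the same corollary.

Finally, flat local extensions preserve the minimal number of generators of an ideal. So $(y)\bar A_I$ is locally generated by $k+1$ elements, and Lemma \ref{koszul}(2) applies.
\end{proof}

\begin{theo}\label{overZ}
The $\Lambda$-module $\LL(X,\LC)$ is equivalent to $\bigoplus_j(\Sigma^{-j}\Lambda)^{\oplus b_j}$.
\end{theo}

\begin{proof}
By Proposition \ref{kunneth} we may assume that $G$ is simple. We verify the hypotheses of Lemma \ref{free} for $\LL(Y)$. They pass to its summand $\LL(X,\LC)$, and \eqref{ahss} then determines the degrees.

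By Theorem \ref{numerical}, the spectral sequences \eqref{ahss} start with torsion-free groups, so they degenerate. Together with Corollary \ref{ineq}, this shows that $W^*(Y_\R)$ is torsion-free.

Next we show that $A/(y)$ has no $2$-torsion. Let $\mathfrak k$ be the kernel of the ring map $A/(y)\to W^*(Y_\R)$. It contains all the torsion. Since \eqref{kss} degenerates, $\bar A_I/(y)\to W^*(Y_\C)$ is injective, so every element of $\mathfrak k$ is divisible by $2$ in $A/(y)$. As $W^*(Y_\R)$ is torsion-free, it follows that $\mathfrak k=2\mathfrak k$. A surjective endomorphism of a noetherian module is injective, which proves the claim.

The Bockstein sequence now shows that $H_p(y;A)\to H_p(y;\bar A_I)$ is surjective for $p=0,1$. The group $H_p(y;A)$ is a summand of $E^2_p$ in the spectral sequence for $N$. For $p\le1$ it consists of permanent cycles, since the differentials lower $p$ by at least $2$. The image of $\pi_*N$ in $W^*(Y_\C)$ is thus a subring whose associated graded ring contains $H_0$ and $H_1$. By Theorem \ref{numerical} it is the whole ring. Hence $\pi_*\LL(Y)\to\pi_*\LL(Y)_\C$ is surjective.
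\end{proof}

\subsection{Proof of Theorem \ref{main}}
The statement on Witt groups follows from Theorem \ref{overZ} and Proposition \ref{kunneth}.

Write $\KK_0(X)=\Z^p\oplus\Z_-^q\oplus\Z[C_2]^{m'}$ for the twisted duality. Represent a basis of $W^*(X,\LC)$ by Poincar\'e objects $E_s$. By Proposition \ref{kunneth}, their classes form a basis of the Tate cohomology of $\KK_0(X)$. Thus $p+q=\sum b_j$ and $m'=m$.

Since $GL_n(\Z)\to GL_n(\F_2)$ is surjective, there are bases of $\Z^p$ and $\Z_-^q$ with the same Tate classes as the $E_s$. After adding hyperbolic objects to the $E_s$, we may assume that the $[E_s]$ are these bases. Choose perfect complexes $V_1,\dots,V_m$ representing generators of the summands $\Z[C_2]$. Tensoring with the $E_s$ and the $V_l$ defines a Poincar\'e functor
\[
\prod_s\Perf(S)\times\mathrm{Hyp}(\Perf(S))^m\longrightarrow\Perf(X\times S),
\]
where the factor indexed by $s$ has duality with values in $\NC[i-\deg E_s]$. It is an equivalence on L-theory by the first part. It is an equivalence on K-theory by Proposition \ref{kunneth}, because $\KK(X)$ is free over $\KK(\Z)$ on any basis of $\KK_0(X)$. By Theorem \ref{formal} it is an equivalence on $GW$. Since $GW(\mathrm{Hyp}(\Perf(S)))=\KK(S)$, the theorem follows.\qed

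\subsection{Flag bundles}
Let $\mathsf B$ be a Borel subgroup of a split reductive group acting on $X$, and suppose that $\LC$ is $\mathsf B$-linearized. For instance, the bilinear bundles with a complete flag in \cite{HMX} are the torsors under a Borel subgroup of $SO_{2n}$. Let $d_1,d_2,\dots$ list each integer $j$ exactly $b_j$ times.

\begin{Coro}\label{bundles}
There are characters $\mu_s$ of $\mathsf B$ such that, for every $\mathsf B$-torsor $E$ over a regular noetherian scheme $S$ of finite dimension,
\[
W^i(E\times^{\mathsf B}X,\LC\otimes\NC)\cong\bigoplus_sW^{i-d_s}(S,\NC\otimes\NC_{\mu_s}).
\]
\end{Coro}

\begin{proof}
By homotopy invariance, Lemma \ref{torsor} also holds for $\mathsf B$-torsors. So the pullback of $a\in W^*(X,\LC)$ along the action map is uniquely of the form $\sum_\mu\langle\mu\rangle\,p_\mu(a)$, with $\mu\in X^*(\mathsf B)/2$. The axioms of an action show that the $p_\mu$ are orthogonal idempotents with sum $1$. Their images are graded projective over $\pi_*\Lambda$, hence free, since $\epsilon$ is nilpotent. Choose a basis $a_s$ with $p_{\mu_s}(a_s)=a_s$.

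Now apply Lemma \ref{torsor} to $E\times X\to E\times^{\mathsf B}X$, and take the $\mu_s$-component of $1\times a_s$. Over any open subset of $S$ on which $E$ is trivial, this class restricts to $a_s$. Theorem \ref{main} and Zariski descent finish the proof.
\end{proof}

\appendix
\section{Proof of Proposition \ref{colength}}

If $J$ is empty or contains all simple roots, then $c=1$. We exclude these cases.

\subsection{Classical types}\label{classical}
Let $G$ be $SL_n$, $\Spin_{2n+1}$, $Sp_{2n}$ or $\Spin_{2n}$. Up to automorphisms, $H=SL_2^l\times H'$, where the factors $SL_2$ come from blocks $GL_2$. The group $H'$ is respectively $1$, $\Spin_{2m+1}$, $Sp_{2m}$ or $\Spin_{2m}$, and is trivial if $m=0$. Here $m=0$ in type $A$, $m$ is even in type $D$, $2l+m\le n$, and $k=l+m$.

For an arbitrary field $F$, let $R_F$ be the polynomial ring on $u_1,\dots,u_l$ and the following variables:
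\begin{itemize}
\item in type $B$, the variables $e_1,\dots,e_{m-1},z$, and we put $e_m=z^2$;
\item in type $C$, the variables $e_1,\dots,e_m$;
\item in type $D$, the variables $e_1,\dots,e_{m-2},z,z'$, and we put $e_{m-1}=zz'$ and $e_m=(z+z')^2$.
\end{itemize}
Put $e_0=1$ and $\pi=u_1\cdots u_l$. If $m=0$, put $z=1$ and $z'=0$. Let $\mathfrak b_F$ be generated by the $e_j$ with $j$ odd and by the nonconstant coefficients of
\begin{equation}\label{whitney}
\prod_i(1+u_i^2t)\cdot\sum_je_{2j}t^j.
\end{equation}
When $n=2l+m$, add the generator $\pi z$ in types $A$ and $B$, and the generators $\pi z,\pi z'$ in type $D$.

\emph{The ideal $\mathfrak b_F$ has $k+1$ generators and colength independent of $F$.} Without the added generators we have $k$ weighted homogeneous equations whose only zero is the origin. The colength of such a complete intersection depends only on the degrees. With the added generators there are three cases.
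\begin{itemize}
\item If $m=0$, or if $m$ is even in type $B$, the last coefficient $(\pi z)^2$ of \eqref{whitney} is replaced by $\pi z$.
\item If $m$ is odd in type $B$, the quotient is $R'\oplus(R'/\pi)z$, where $R'$ is the complete intersection in the variables other than $z$. The ring $R'/\pi$ is also a complete intersection, since $\pi$ divides the last coefficient.
\item If $m>0$ in type $D$, the last coefficient is redundant. The ideal $(zz',\pi z,\pi z')$ has a Hilbert--Burch resolution independent of $F$. The remaining $k-2$ equations form a regular sequence modulo it.
\end{itemize}

\emph{Characteristic $\ne2$.} Identify $R_F$ with $H^*(BK_J;F)$ as follows. The $u_i$ are the Euler classes of the factors $SO(2)$. In type $C$, the $e_j$ are the Chern classes of $U(m)$, with the sign $(-1)^{j/2}$ for even $j$. In types $B$ and $D$, let $p_j$ be the Pontryagin classes of $SO(m)$ and $p'_j$ those of the other orthogonal factor. Put $e_{2j}=p_j$. In type $B$, put $e_{2j-1}=p'_j-p_j$ and let $z$ be the Euler class of the even-dimensional factor. In type $D$, put $e_{2j-1}=(p_j-p'_j)/4$ and let $z\pm z'$ be the two Euler classes. The Whitney formula gives $\fa_F=\mathfrak b_F$.

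\emph{Characteristic $2$.} Identify $R_{\F_2}$ with $R(H)/2$ as follows. The $u_i$ are the standard characters of the factors $SL_2$, and $z,z'$ are the spin or half-spin characters of $H'$. The $e_j$ are the elementary symmetric functions of $v_i=x_i+x_i^{-1}$, where the $x_i$ are the usual torus coordinates of $H'$.

In types $B$, $C$ and $D$, the polynomial $\prod_{i=1}^n(1+v_it)$ for $G$ restricts to $\prod(1+u_i^2t^2)\sum e_jt^j$. If $n=2l+m$, the spin or half-spin characters of $G$ are self-dual and restrict to $\pi z$ and $\pi z'$.

In type $A$, the generating function of the exterior powers restricts to $(1+t)^{n-2l}\prod(1+u_it+t^2)$. So every elementary symmetric function of the $u_i$ is the restriction of some $f\in R(G)$, and its square is the restriction of the self-dual element $ff^*$. If $n=2l$, the middle exterior power restricts to $\pi$ modulo $2$. In all types, therefore, $\mathfrak b_{\F_2}\subset\fa_2$.

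\subsection{Exceptional types in characteristic different from two}\label{odd}
We may compute the colength in $F[\fs]$ and divide by $|\WW(K_J)|$. By flatness, the number of generators may be computed there too.

To locate $\fs$ we use Cayley transforms \cite[VI.7]{Kn}. Outside type $E_6$, a Cartan subalgebra of $K$ is one of $G$. Let $\Gamma$ be a set of strongly orthogonal noncompact roots such that $\Gamma^\perp$ is spanned by roots. Its Cayley transform is a Cartan subalgebra with compact part $\Gamma^\perp$. The centralizer of the split part is a real Levi subgroup, whose roots are those lying in $\Gamma^\perp$. For this Levi subgroup we have $\fs=\Gamma^\perp$. The table in Proposition \ref{colength} lists all special subsets up to conjugacy.

\medskip\noindent\emph{Type $G_2$.} The generators are $x_1^2$ and $x_2^2$. They cut out colength $2$ on any line.

\medskip\noindent\emph{Type $F_4$.} Use coordinates $(x_1,x_2,x_3;x_0)$. The generators are $x_0^2$ and the elementary symmetric functions of $x_1^2,x_2^2,x_3^2$. The noncompact roots are $\pm x_i\pm x_0$ and $\pm x_1\pm x_2\pm x_3\pm x_0$. We find:
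\[
\begin{array}{c|c|c|c}
J&\fs&\text{ideal}&|\WW(K_J)|\\\hline
A_1&(a,a,a;a)&(a^2)&1\\
\tilde A_1&(a,a,0;0)&(a^2)&1\\
A_1+\tilde A_1&(a+b,a-b,a;a)&(a^2,b^2)&1\\
B_2&(a,a,b;b)&(a^2,b^2)&2\\
B_3&(a,b,d;d)&(d^2,a^2+b^2,a^2b^2)&8\\
C_3&(a,b,d;a+b+d)&(c_2,c_1^2,c_1c_3,c_3^2)&6
\end{array}
\]
In the last row the $c_j$ are the elementary symmetric functions of $a,b,d$.

\medskip\noindent\emph{Type $E$.} Index the coordinates $x_g$ of a Cartan subalgebra of $\mathfrak{so}(16)$ by $g\in\F_2^3$. The eight sign characters $\sigma$ of $\F_2^3$ give orthogonal noncompact roots $\rho_\sigma=\frac12(\sigma(g))_g$ of $E_8$. The $E_8$ lattice consists of the vectors
\begin{equation}\label{hamming}
\tfrac12\textstyle\sum n_\sigma\rho_\sigma,\qquad
\{\sigma:n_\sigma\text{ odd}\}\text{ empty, an affine plane, or everything.}
\end{equation}
The hyperplane $\rho_1^\perp$ gives $\mathfrak{su}(8)\subset E_7$, and deleting the coordinate $n_1$ gives the weight lattice of $E_7$.

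We may take $\fs$ to be spanned by the $\rho_\sigma$ with $\sigma$ in a set $\Sigma$. Let $\alpha,\beta,\gamma$ be a basis of the characters, and put $\Pi=\gamma\langle\alpha,\beta\rangle$. In the following table $1\le i\le4$.
\[
\begin{array}{c|c|c|l}
G&J&\Sigma&\text{coordinates }x_g\\\hline
E_7,E_8&kA_1,\ k\le3&\subset\{\alpha,\beta,\gamma\}&\pm u_1\pm u_2\pm u_3\quad(u_j=0\text{ for }j>k)\\
E_7,E_8&D_4&\Pi&\pm a_i\\
E_7,E_8&D_6&\text{all but }1,\alpha&a_i,\ a'_i\quad(\sum a_i=\sum a'_i=0)\\
E_7&(3A_1)''&\{\alpha,\beta,\alpha\beta\}&a_i,\ a_i\quad(\sum a_i=0)\\
E_7&4A_1&\{\alpha,\beta,\alpha\beta,\gamma\}&a_i\pm u\quad(\sum a_i=0)\\
E_7&D_4+A_1&\Pi\cup\{\alpha\}&u\pm a_1,\ u\pm a_2,\ -u\pm a_3,\ -u\pm a_4\\
E_8&4A_1&\{1,\alpha,\beta,\gamma\}&u_0\pm u_1\pm u_2\pm u_3\\
E_8&D_4+A_1&\Pi\cup\{1\}&u\pm a_i\\
E_8&E_7&\text{all but }1&\sum x_g=0
\end{array}
\]
The equations are $\prod(t-x_g)=t^8$ for $E_7$. For $E_8$ they are $\prod(t^2-x_g^2)=t^{16}$ and $\prod x_g=0$. In the first two rows the $x_g$ come in opposite pairs, and the two systems generate the same ideal.

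These two rows also cover $E_6$, with the $x_g$ the weights of the standard representation of $Sp(4)$. For $D_4$ the ranks agree. For $kA_1\subset A_5$, the only nontrivial $8$-dimensional symplectic representation of $\mathfrak{so}(6)$ is the sum of the half-spin representations.

\smallskip\noindent\emph{The cases $kA_1$ $(k\le3)$, $D_4$ and $(3A_1)''$.} Let $t^4+c_2t^2+c_3t+c_4$ have as roots the $\pm u_1\pm u_2\pm u_3$ with an even number of minus signs. The equation is $(t^4+c_2t^2+c_4)^2-c_3^2t^2=t^8$. So the ideal is generated by the first $k$ of $c_2,c_4,c_3^2$, and $c=2^kk!$. For $D_4$ the generators are the elementary symmetric functions of the $a_i^2$, so $c=384/16$. For $(3A_1)''$ they are those of the $a_i$, so $c=24$.

\smallskip\noindent\emph{The case $4A_1\subset E_7$.} With $Q(t)=\prod(t-a_i)$, the equation is $Q(t+u)Q(t-u)=t^8$. Degrees $2,3,4$ give $Q=t^4+2u^2t^2-3u^4$. The product is then $t^8-64u^6t^2$. We get a complete intersection with $c=2\cdot3\cdot4\cdot6$.

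\smallskip\noindent\emph{The cases $D_6,\ D_4+A_1\subset E_7$.} Let $c_j$ and $c'_j$ be the elementary symmetric functions of the first and last four coordinates. The equation is $(\sum c_j)(\sum c'_j)=1$.

For $D_6$, degrees $2,3,4$ give $c_2=-c'_2=x$, $c_3=-c'_3=w$ and $c_4+c'_4=x^2$. For $D_4+A_1$, put $w=2u$. Then $c_1=-c'_1=2w$, $c_3=wc_2-w^3$ and $c'_3=w^3-wc'_2$. Degrees $2,3,4$ give $c_2=2w^2+x$, $c'_2=2w^2-x$, $xw=0$ and $c_4+c'_4=x^2$. With $y=c'_4-c_4$, the quotient in both cases is
\begin{equation}\label{Rs}
F[x,y,w]/(xw,\ yw,\ y^2-x^4,\ xy-w^s),
\end{equation}
where $s=2$ for $D_6$ and $s=6$ for $D_4+A_1$. In total we have used $k+1$ equations.

The first three equations of \eqref{Rs} define the union of a plane curve and the $w$-axis, which is Cohen--Macaulay. The last equation meets these with multiplicities $6$ and $s$. So \eqref{Rs} has dimension $6+s$ over any field. For $D_6$ this gives $c=8$. For $D_4+A_1$, the ring $F[\fs]$ has rank $64$ over $F[w,c_2,c_4,c'_2,c'_4]$, so $c=12\cdot64/16=48$.

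\smallskip\noindent\emph{The case $4A_1\subset E_8$.} The equations are polynomials in the elementary symmetric functions $p_1,\dots,p_4$ of $u_0^2,\dots,u_3^2$. The case $3A_1$ shows that those of degree less than $8$ generate $(p_1,p_2,p_3)$. Modulo this ideal, $\prod x_g$ is a multiple of $p_4$. Evaluate at $u_j=\zeta^j$, where $\zeta^4=-1$. There $p_1=p_2=p_3=0$, while each $x_g$ has the form $2\zeta^a/(1\pm\zeta)\ne0$. So the ideal is $(p_1,\dots,p_4)$ and $c=384$.

\smallskip\noindent\emph{The case $D_4+A_1\subset E_8$.} With $Q(t)=\prod(t^2-a_i^2)$, the equations are $Q(t+u)Q(t-u)=t^{16}$ and $Q(u)=0$. Degrees $2,4,6,8$ of the first equation give
\[
Q=t^8+4u^2t^6-2u^4t^4+52u^6t^2-1079u^8.
\]
Then $Q(u)=-2^{10}u^8$, and the remaining equations are multiples of $u^8$. Hence $c=2\cdot4\cdot6\cdot8\cdot8/16=192$.

\smallskip\noindent\emph{The case $D_6\subset E_8$.} The equations are
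\[
c_4c'_4=0,\qquad \big((1+c_2+c_4)^2-c_3^2\big)\big((1+c'_2+c'_4)^2-c_3'^2\big)=1.
\]
We work in the subring generated by $c_2,c_4,c_3^2,c'_2,c'_4,c_3'^2$, so the result must be multiplied by $4$. The first three nonzero degrees let us write
\[
c_2=-c'_2=x,\quad c_4=\tfrac12(x^2-y),\quad c'_4=\tfrac12(x^2+y),\quad c_3^2=xy-2z,\quad c_3'^2=xy+2z.
\]
Give $x,y,z$ weights $1,2,3$. The equations of weight at most $6$ become
\[
xz=0,\qquad y^2=x^4,\qquad yz=x^3y,\qquad z^2=x^6.
\]
They imply $x^4y=x^7=0$. So the quotient is spanned by the twelve monomials
\begin{equation}\label{twelve}
1,x,\dots,x^6,\qquad y,xy,x^2y,x^3y,\qquad z,
\end{equation}
and the equations of higher weight are redundant. In weights at most $6$ there are $23$ monomials and $11$ monomial multiples of the four relations. The dimension is therefore exactly $12$, and $c=48$.

\smallskip\noindent\emph{The case $E_7\subset E_8$.} Here $r=k+1$. In the elementary symmetric functions $c_j$ of the $x_g$, the equations are $c_2=c_4=c_8=0$, $2c_6=c_3^2$, and
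\[
c_3c_5=0,\qquad c_5^2=-2c_3c_7,\qquad c_3^4=8c_5c_7,\qquad c_7^2=0.
\]
The quotient is spanned by $1,c_3,c_3^2,c_3^3,c_3^4,c_5,c_5^2,c_7$. In degrees at most $12$ there are $12$ monomials in $c_3,c_5,c_7$ and $4$ monomial multiples of the relations. So $c=8$.

\smallskip
For Example \ref{e8}, the deck transformation of $K/K_I\to X(\R)$ acts on $SU(8)$ by an outer automorphism, so it sends $c_j$ to $(-1)^jc_j$. This gives untwisted classes in degrees $0,12,20,24$ and twisted classes in degrees $6,10,14,18$. Since $X$ has relative dimension $57$ and $\omega_X=\mathcal O(-29)$, Poincar\'e duality supplies the other eight classes. They lie in degrees $39,43,47,51$ (untwisted) and $33,37,45,57$ (twisted).

\subsection{Exceptional types in characteristic two}
Let $L_J$ be the lattice of weights of $G$ lying in the span of $J$. By the norm of a weight we mean its squared length. For $q>0$, the sum of $e^\mu$ over all weights of $G$ of norm $q$ is a self-dual virtual character of even rank. The involution $-w_J$ preserves the restriction of a weight to $H$, and its fixed lattice is $L_J$. Cancelling the other weights in pairs, we get
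\[
\Theta_q:=\sum_{\mu\in L_J,\ |\mu|^2=q}e^\mu\ \in\ \fa_2.
\]
The lattice $L_J$ is the root lattice of $J$ except for $(3A_1)''$, $4A_1$, $D_4+A_1$ and $D_6$ in $E_7$. For $E_7$ this follows from \eqref{hamming}. For the other groups the quotient is a $2$-group contained in a group of order $1$ or $3$. In the four exceptions the root lattice has index $2$ in $L_J$, and the other coset contains weights of norm $\frac32$.

We use two elementary facts. First, the orbit sum of a dominant weight $\mu$ is the corresponding monomial in the fundamental orbit sums, plus monomials attached to dominant weights $\nu<\mu$. These have smaller norm. Accordingly we speak of the norm of a monomial.

Second, let $\theta_q$ be the sum of $e^\mu$ over the vectors of norm $q$ in $\Z^6$, and keep the notation $v_i,e_j,z,z'$ of Section \ref{classical}. Modulo $2$ we have $x_i^2+x_i^{-2}=v_i^2$ and $x_i^3+x_i^{-3}=v_i^3+v_i$. Expanding monomial symmetric functions gives
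\begin{equation}\label{theta}
\begin{array}{c|l|l}
q&\text{orbits under signed permutations}&\theta_q\\\hline
2&1^2&e_2\\
4&1^4;\ 2&e_4+e_1^2\\
6&1^6;\ 21^2&e_6+e_1e_3\\
8&21^4;\ 2^2&e_1e_5+e_2^2\\
12&2^3;\ 31^3;\ 2^21^4&e_3^2+(e_1^2e_4+e_1e_5)+e_2e_6\\
14&2^31^2;\ 31^5;\ 321&e_3e_5+e_1^2e_6+(e_1e_2e_3+e_3^2+e_1^2e_4+e_1e_5).
\end{array}
\end{equation}
For $\Z^m$ with $m<6$, set $e_j=0$ for $j>m$. Note that $R(\Spin_{2m})/2$ is free of rank $4$ over $\F_2[e_1,\dots,e_m]$.

\smallskip\noindent\emph{Products of $A_1$.} In $G_2$ and $F_4$, the sums over the roots of each length are the $u_i^2$. In type $E$, the elements $\Theta_2,\Theta_4,\Theta_6,\Theta_8+\Theta_2^2$ are the elementary symmetric functions of the $u_i^2$. This gives colength $2^kk!$ for $k\le4$. For $(3A_1)''$ and $4A_1$ in $E_7$, replace the last of the $k$ functions by $\Theta_{3/2}=u_1u_2u_3$. The colengths become $2\cdot4\cdot3=24$ and $2\cdot4\cdot6\cdot3=144$.

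\smallskip\noindent\emph{The cases $B_2,B_3,C_3\subset F_4$.} For $B_m$ we have $L_J=\Z^m$ and $\Theta_j=e_j$ for $j\le m$. Since $e_m=z^2$, the colength is $2$. For $C_3$, the lattice consists of the vectors of even norm in $\Z^3$. The elements $\theta_2,\theta_4,\theta_6,\theta_{12}$ are $e_2,e_1^2,e_1e_3,e_3^2$, and the colength is $3$.

\smallskip\noindent\emph{The case $D_4$.} The quotient of $\F_2[e_1,\dots,e_4]$ by $\theta_2,\theta_4,\theta_6,\theta_{12}$ is $\F_2[e_1,e_3]/(e_1e_3,e_3^2+e_1^4)$. It has dimension $6$, so the colength is $24$.

\smallskip\noindent\emph{The case $D_4+A_1\subset E_7$.} Up to triality, $L_J$ consists of the $(\nu,j)\in\Z^4\times\Z$ with even coordinate sum, and the norm is $|\nu|^2+j^2/2$. Let $w$ be the standard character of $SL_2$. Then
\[
\Theta_{3/2}=e_1w,\quad \Theta_{7/2}=e_3w,\quad \Theta_2=\theta_2+w^2,\quad
\Theta_4=\theta_4+\theta_2w^2,\quad \Theta_6=\theta_6+\theta_4w^2,
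\]
and $\Theta_{12}\equiv\theta_{12}$ modulo $w$. In the quotient of $\F_2[e_1,\dots,e_4,w]$ by these six elements we have $e_2=w^2$, $e_4=e_1^2+w^4$ and $e_1e_3=w^6$. So the ideal $(w)$ is spanned by $w,\dots,w^6$. The quotient by it has dimension $6$, by the previous case. The colength is at most $4\cdot12=48$.

\smallskip\noindent\emph{The case $D_6\subset E_7$.} The second coset of $L_J$ contains the weights of one half-spin character, say $z$. Its monomials of norm at most $\frac{15}2$ are
\[
z\ (\tfrac32),\qquad e_1z'\ (\tfrac72),\qquad e_2z\ (\tfrac{11}2),\qquad e_3z',\ e_1^2z\ (\tfrac{15}2).
\]
Using $\Theta_{3/2},\Theta_{7/2},\Theta_{15/2}$, we find that $z,e_1z',e_3z'\in\fa_2$. Modulo $z$ we have $e_5=0$ and $e_6=z'^2$. Adding $\theta_2,\theta_4,\theta_6,\theta_{12}$ gives seven elements. Their quotient is \eqref{Rs} with $(x,y,w)=(e_1,e_3,z')$ and $s=2$, so the colength is $8$.

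\smallskip\noindent\emph{The case $D_6\subset E_8$.} Use the six elements of \eqref{theta} and $\theta_{20}$. Eliminate $e_2,e_4,e_6$, and rename $e_1,e_3,e_5$ as $x,y,z$. The other three elements of \eqref{theta} give
\[
xz=0,\qquad y^2=x^4,\qquad yz=x^3y.
\]
So the $\F_2[x,y]$-submodule generated by $1$ and $z$ is spanned by \eqref{twelve}. The $e_j$ are the fundamental orbit sums for signed permutations, and $e_5^2$ is the only monomial of norm at most $20$ divisible by $e_5^2$. Thus $\theta_{20}$ puts $z^2$ in this submodule, which is then the whole quotient. The colength is at most $4\cdot12=48$.

\smallskip\noindent\emph{The case $E_7\subset E_8$.} Let $\chi_1,\dots,\chi_7$ be the fundamental orbit sums in Bourbaki's numbering. They have even rank, so no $\Theta_q$ has a constant term. We use $q=2,4,6,8,12,14,20,30$.

We have $\Theta_2=\chi_1$ and $\Theta_4=\chi_6$. Put $(x,y,z)=(\chi_7,\chi_2,\chi_5)$. From the inverse Cartan matrix, the nonconstant monomials in $x,y,z,\chi_3,\chi_4$ that have norm at most $20$ and weight in the root lattice are
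\[
\chi_3,\ x^2\ (6),\qquad xy\ (8),\qquad \chi_4\ (12),\qquad y^2,\ xz\ (14),\qquad yz,\ x^2\chi_3\ (20).
\]
Write $*$ for unspecified elements of $\F_2$. The corresponding relations give successively
\[
\chi_3=x^2,\quad xy=*x^2,\quad \chi_4=*x^2,\quad y^2=xz+*x^2,\quad yz=x^4+*x^2+*y^2.
\]
After adding multiples of $x$ to $y$ and $z$, we have
\[
xy=0,\qquad y^2=xz,\qquad yz=x^4+*x^2+*y^2.
\]
Hence $y^3=0$ and $x^5=*x^3$. So the $\F_2[x,y]$-submodule generated by $1$ and $z$ is spanned by $1,x,x^2,x^3,x^4,y,y^2,z$. The monomial $z^2$ has norm $30$, and its proper multiples have larger norm. Thus $\Theta_{30}$ puts $z^2$ in this submodule, and the colength is at most $8$. This completes the proof of Proposition \ref{colength}.\qed

\begin{thebibliography}{HMW}

\bibitem[Ba]{Ba} T. Bachmann, Motivic and real \'etale stable homotopy theory, Compos. Math. 154 (2018).

\bibitem[BC]{BC} P. Balmer and B. Calm\`es, Witt groups of Grassmann varieties, J. Algebraic Geom. 21 (2012), 601--642.

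\bibitem[BFN]{BFN} D. Ben-Zvi, J. Francis and D. Nadler, Integral transforms and Drinfeld centers in derived algebraic geometry, J. Amer. Math. Soc. 23 (2010).

\bibitem[CDH]{CDH} B. Calm\`es, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus and W. Steimle, Hermitian K-theory for stable $\infty$-categories I--IV, arXiv:2009.07223, 2009.07224, 2009.07225, 2611.13248.

\bibitem[CHN]{CHN} B. Calm\`es, Y. Harpaz and D. Nardin, A motivic spectrum representing Hermitian K-theory, preprint, 2024.

\bibitem[CH]{CH} B. Calm\`es and J. Hornbostel, Witt motives, transfers and reductive groups, preprint, 2004.

\bibitem[He]{He} T. Hemmert, KO-theory of complex flag varieties of ordinary type, arXiv:1902.00713.

\bibitem[HZ]{HZ} T. Hemmert and M. Zibrowius, The Witt rings of many flag varieties are exterior algebras, arXiv:2112.00598.

\bibitem[HX1]{HX1} T. Huang and H. Xie, The connecting homomorphism for Hermitian K-theory, arXiv:2311.02318.

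\bibitem[HX2]{HX2} T. Huang and H. Xie, Hermitian K-theory of Lagrangian Grassmannians via reducible Gorenstein models, arXiv:2508.07166.

\bibitem[HMX]{HMX} T. Hudson, A. Martirosian and H. Xie, Witt groups of spinor varieties, arXiv preprint, 2021.

\bibitem[HMW]{HMW} T. Hudson, \'A. K. Matszangosz and M. Wendt, Chow--Witt rings and topology of flag varieties, arXiv:2302.11003.

\bibitem[Ja]{Ja} J. C. Jantzen, Representations of algebraic groups, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Kn]{Kn} A. W. Knapp, Lie groups beyond an introduction, 2nd ed., Birkh\"auser, 2002.

\bibitem[Lu]{Lu} J. Lurie, Higher algebra, 2017.

\bibitem[Mc]{Mc} J. McCleary, A user's guide to spectral sequences, 2nd ed., Cambridge Univ. Press, 2001.

\bibitem[Ne]{Ne} A. Nenashev, On the Witt groups of projective bundles and split quadrics: geometric reasoning, J. K-Theory 3 (2009), 533--546.

\bibitem[Pa]{Pa} I. Panin, On the algebraic K-theory of twisted flag varieties, K-Theory 8 (1994), 541--585.

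\bibitem[Ro]{Ro} H. Rohrbach, Hermitian K-theory of Grassmannians, arXiv:2309.14896.

\bibitem[SX]{SX} S. Sood and C. Xu, On the Hermitian K-theory of Grassmannians, arXiv:2504.03969.

\bibitem[St]{St} R. Steinberg, On a theorem of Pittie, Topology 14 (1975), 173--177.

\bibitem[Wa]{Wa} C. Walter, Grothendieck--Witt groups of projective bundles, preprint, 2003.

\bibitem[WW]{WW} M. Weiss and B. Williams, Products and duality in Waldhausen categories, Trans. Amer. Math. Soc. 352 (2000), 689--709.

\bibitem[Z1]{Z1} M. Zibrowius, Witt groups of complex cellular varieties, Doc. Math. 16 (2011), 465--511.

\bibitem[Z2]{Z2} M. Zibrowius, KO-rings of full flag varieties, arXiv:1208.1497.

\bibitem[Z3]{Z3} M. Zibrowius, Twisted Witt groups of flag varieties, arXiv:1305.6492.

\end{thebibliography}
\end{document}
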